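\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{finiteness}[theorem]{Finiteness Theorem}
\newtheorem{recurrence}[theorem]{Recurrence Theorem}
\newtheorem{entropy}[theorem]{Entropy Theorem}
\newtheorem{integrability}[theorem]{Integrability Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{{\it Proof.}}{\hfill$\diamondsuit$\medskip}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{On recurrence and entropy in integrable systems:\\
A fiberwise algebraic approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Liouville--Arnold theorem leaves aside the singular levels of an
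integrable system, and for $C^\infty$ integrals these levels may be
chaotic. We regard the symplectic form and the integrals as a geometric
structure, and study its infinitesimal isometries. We prove that every
recurrent orbit of a real-analytic integrable system is quasi-periodic,
whatever the singularities. In particular the topological entropy
vanishes, and a closed simply connected manifold with an analytically
integrable geodesic flow is rationally elliptic. For $C^\infty$ metrics
with integrals polynomial in the momenta, the entropy still vanishes, and
all minimal sets are tori.
\end{abstract}

\medskip
\paragraph{Content.} In \S\ref{Commutative}, we consider geometric
structures whose formal Killing fields commute, and describe the
recurrence of their automorphisms. The scheme resembles Zeghib's approach
\cite{Ze} to Gromov's theory \cite{Gr}. There one encloses the graph of a
transformation group in a fiberwise algebraic set, uses a Noetherian
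argument to stop at a finite order, and then compares infinitesimal
integrability with actual integrability. Our structures are not rigid, and
the orbits that interest us avoid the generic open set. So we work
along a single orbit closure.

In \S\ref{Hamiltonian}, we observe that an integrable system defines such
a structure, provided that its integrals are nowhere dependent to infinite
order. This gives the main result, Theorem \ref{main}. It settles the
analytic case of Paternain's conjecture that integrable geodesic flows have
zero entropy, which Bolsinov and Taimanov disproved for $C^\infty$
integrals. Earlier work is discussed in \S\ref{comments}. The two longer
proofs are postponed to \S\ref{Proofs}.


\section{Commutative structures}
\label{Commutative}

Let $X$ be a $C^\infty$ manifold of dimension $m$. By a {\it structure}
$\sigma$ we mean a finite family of $C^\infty$ tensor fields on $X$,
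functions included. Throughout, the group $\Gamma=\Z$ or $\R$ acts smoothly
on $X$ and preserves each member of $\sigma$. In the {\it analytic case},
$X$, $\sigma$ and the action are all real-analytic.

A point $x$ is {\it recurrent} if $\gamma_i x\to x$ for some sequence in
$\Gamma$ with $|\gamma_i|\to\infty$. A compact invariant set is
{\it quasi-periodic} if it is an embedded submanifold, diffeomorphic to a
compact abelian Lie group on which $\Gamma$ acts by translations with dense
orbits. For a flow, this is a torus with a linear flow. For a
diffeomorphism, it is a finite union of tori, cyclically permuted.

\paragraph{Formal Killing fields.} For $x\in X$, let $\kk^k(x)$ be the
space of formal vector fields $\xi$ at $x$ such that
$$j^k_x({\cal L}_\xi\sigma)=0 .$$
We do not require $\xi(x)=0$. This condition involves only the $(k+1)$-jets
of $\xi$ and $\sigma$. The intersection $\kk(x)=\bigcap_k\kk^k(x)$ is the
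Lie algebra of {\it formal Killing fields}. Evaluation at $x$ gives
subspaces of $T_xX$,
$$\Delta^k(x)=\{\xi(x):\xi\in\kk^k(x)\},\qquad
\Delta(x)=\{\xi(x):\xi\in\kk(x)\}.$$
We call $\sigma$ {\it commutative} if $\kk(x)$ is abelian for every $x$.
This Lie algebra is allowed to have infinite dimension.

\paragraph{Infinitesimal isometries.} A germ of diffeomorphism $\psi$
sending $x$ to $y$ is an {\it isometry of order $k$} if
$j^k_x(\psi^*\sigma)=j^k_x\sigma$. Its derivative then maps
$\Delta^{k-1}(x)$ onto $\Delta^{k-1}(y)$. The condition is algebraic in the
invertible jet $j^{k+1}_x\psi$, with coefficients that are smooth in
$(x,y)$. It thus defines a fiberwise algebraic set over $X\times X$, in the
spirit of \cite{Ze}, which contains the jets of all the elements of
$\Gamma$. The projection of this set is an equivalence relation on $X$.
Denote the class of $x$ by $S^k(x)$.

Let $J^k\to X$ be the bundle of $k$-jets of families of tensors of the same
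type as $\sigma$. Let $\OO^k(x)\subset J^k$ be the set of images of
$j^k_x\sigma$ under all germs of diffeomorphisms. Then
$$S^k(x)=(j^k\sigma)^{-1}(\OO^k(x)).$$
Over a chart, $J^k$ becomes $\R^m\times W$ and $\OO^k(x)$ becomes
$\R^m\times O$. Here $W$ is a vector space, and $O$ is an orbit in $W$ of
the real algebraic group $G$ of $(k+1)$-jets of diffeomorphisms of
$(\R^m,0)$. Such an orbit is semi-algebraic. Being homogeneous, it is an
embedded analytic submanifold, and in particular it is locally closed.

The classes themselves may be fractal. We say that $u\in T_yX$ is a
{\it secant} of a set $S$ at $y\in S$ if, in a chart,
$u=\lim c_i(y_i'-y_i)$, where $c_i\in\R$ and $y_i,y_i'\in S$ tend to $y$.

\begin{lemma}\label{classes}
{\rm (i)} The class $S^k(x)$ is $\Gamma$-invariant and locally closed. In
the analytic case it is semi-analytic.

{\rm (ii)} For $y\in S^k(x)$, the space $\Delta^k(y)$ consists of the
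vectors $u$ such that $D_y(j^k\sigma)u$ is tangent to $\OO^k(x)$. It
contains all the secants of $S^k(x)$ at $y$.

{\rm (iii)} For each $k$, a compact minimal set lies in a single class, and
an ergodic invariant probability measure is carried by a single class.
\end{lemma}

\begin{proof}
The description above gives (i).

For (ii), take a chart centered at $y$, and view $u$ as a constant vector
field. The $W$-component of $D_y(j^k\sigma)u$ is
$j^k_y({\cal L}_u\sigma)$. The tangent space of $O$ consists of the jets
$j^k_y({\cal L}_\eta\sigma)$ with $\eta(y)=0$. So tangency means that
$u-\eta\in\kk^k(y)$ for some such $\eta$, that is, $u\in\Delta^k(y)$. If
$g$ is a local submersion defining $\OO^k(x)$, then $g\circ j^k\sigma$ is
$C^1$ and vanishes on $S^k(x)$. Its derivative therefore kills the secants.

For (iii), let $Y$ be minimal and $x\in Y$. The set $Y\cap S^k(x)$ is
locally closed and dense in $Y$, hence open in $Y$. It is invariant, so it
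equals $Y$. Finally, $j^k\sigma$ induces a continuous invariant map
$X\to W/G$. Since the orbits are locally closed, a countable family of open
sets separates the points of $W/G$. The preimage of each of them has
measure $0$ or $1$ for an ergodic measure. Thus the map is almost
everywhere constant.
\end{proof}

\paragraph{Stopping at a finite order.} Commutativity is a property of
infinite jets. The next result turns it into a property of finite ones.

\begin{finiteness}\label{finiteness}
Let $\sigma$ be commutative and $x\in X$. For all large $k$, we have
$\Delta^{k-1}(x)=\Delta(x)$, and the isometries of order $k$ fixing $x$ act
on $\Delta(x)$ through a finite group.
\end{finiteness}

\begin{proof}
Fix $j\geq1$. The $j$-jets of elements of $\kk^k(x)$ form a finite
dimensional space, which decreases with $k$. For large $k$ it is therefore
equal to a fixed space $A_j$. Taking $k$ large for both $j$ and $j+1$, we
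see that $A_{j+1}\to A_j$ is onto. Hence each element of $A_1$ extends to a
formal field $\xi$ whose $j$-jet is in $A_j$ for all $j$. For each $k$, the
$(k+1)$-jet of $\xi$ is that of an element of $\kk^k(x)$, so
$\xi\in\kk(x)$. It follows that, for large $k$, the spaces $\kk^{k-1}(x)$,
$\kk^k(x)$ and $\kk(x)$ have the same $1$-jets. In particular
$\Delta^{k-1}(x)=\Delta(x)$.

The $(k+1)$-jets of isometries of order $k$ fixing $x$ form a real
algebraic group $I$, which preserves $\Delta^{k-1}(x)=\Delta(x)$. Its Lie
algebra consists of the jets of elements of $\kk^k(x)$ vanishing at $x$. By
the first paragraph, it acts on $T_xX$ through the maps $D_x\xi$, where
$\xi\in\kk(x)$ and $\xi(x)=0$. For such a $\xi$ and any $\eta\in\kk(x)$,
$$D_x\xi\,(\eta(x))=-[\xi,\eta](x)=0 .$$
So the identity component of $I$ acts trivially on $\Delta(x)$. Since $I$
has finitely many components, we are done.
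\end{proof}

\paragraph{The plane field along a class.} Fix $x$ and $k$ as in the
theorem. Write $S=S^k(x)$, $\OO=\OO^k(x)$ and $d=\dim\Delta(x)$, and let
$\Phi$ be the finite group. Choose a basis $e$ of $\Delta(x)$ which is
orthonormal for a $\Phi$-invariant scalar product. Let $\hat\OO$ be the set
of pairs
$$\bigl(\psi_*(j^k_x\sigma),\ D_x\psi(e)\bigr),$$
where $\psi$ runs over all germs of diffeomorphisms at $x$. The orbit map
$G\to O$ has local analytic sections. Hence $\hat\OO\to\OO$ is a covering
with group $\Phi$, and the frame $D_x\psi(e)$ is a smooth function on
$\hat\OO$, analytic in the analytic case. Diffeomorphisms of $X$ act on
$\hat\OO$, commuting with $\Phi$.

For $y\in S$, the frames lying over $j^k_y\sigma$ are bases of
$$P(y)=\Delta^{k-1}(y)\supset\Delta^k(y).$$
They are all orthonormal for one scalar product on $P(y)$. Together with
Lemma \ref{classes}(ii), this proves the following.

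\begin{corollary}\label{plane}
Along $S$, the $d$-plane field $P$ is continuous, contains the secants of
$S$, and carries a continuous scalar product. Both $P$ and the scalar
product are $\Gamma$-invariant. They are smooth along smooth submanifolds
contained in $S$, and, in the analytic case, analytic along analytic ones.
\end{corollary}

So $\Gamma$ acts on $S$ by isometries, at least infinitesimally. When $S$
can be replaced by a manifold, the conclusion is immediate.

\begin{lemma}\label{isometric}
Suppose that $x$ is recurrent and belongs to an invariant embedded
submanifold $\Sigma\subset S$. Then the closure of its orbit is
quasi-periodic.
\end{lemma}

\begin{proof}
Tangent vectors are secants, so $T\Sigma\subset P$, and $\Sigma$ has an
invariant Riemannian metric. Let $\Sigma_0$ be the component of $x$. By
recurrence, its stabilizer $\Gamma_0$ has finite index in $\Gamma$. The
isometry group of a connected Riemannian manifold, complete or not, is a
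Lie group acting properly \cite{KN}. By recurrence again, the homomorphism
$\Gamma_0\to{\rm Isom}(\Sigma_0)$ is not proper. A homomorphism from $\Z$
or $\R$ to a Lie group which is not proper has relatively compact image.
Hence the orbit closure $Y$ of $x$ is a compact submanifold of $\Sigma$.
The closure of $\Gamma$ in ${\rm Isom}(Y)$ is a compact abelian Lie group.
It acts transitively and faithfully on $Y$, and therefore freely.
\end{proof}

\begin{recurrence}\label{recurrence}
In the analytic case, if $\sigma$ is commutative, then the orbit closure of
every recurrent point is quasi-periodic.
\end{recurrence}

\begin{proof}
We use the following fact \cite[\S7]{BM}. If $E$ is a subanalytic set of
dimension $r$, then the points near which $E$ is an analytic submanifold of
dimension $r$ form an open subset of $E$, whose complement in $E$ is
subanalytic of dimension less than $r$. This decomposition is preserved by
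analytic diffeomorphisms preserving $E$. Apply it to the class $S$ of the
given point $x$, then to the complement, and so on. After finitely many
steps, $S$ is partitioned into invariant analytic submanifolds. Lemma
\ref{isometric} applies to the one containing $x$.
\end{proof}

\paragraph{The smooth case.} Now $S$ has no stratification, and an orbit
may leave every compact subset of $S$. Corollary \ref{plane} is nevertheless
enough to control the entropy.

\begin{entropy}\label{entropy}
{\rm (See \S\ref{proof.entropy} for the proof.)} If $\sigma$ is
commutative, then the topological entropy of $\Gamma$ on every compact
invariant set is zero.
\end{entropy}

Along a minimal set, the plane field $P$ turns out to be integrable to
infinite order. As is pointed out in \cite{Ze}, there is no Frobenius
theorem that would produce a leaf from such a condition on a closed set.
Here recurrence takes its place.

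\begin{integrability}\label{integrability}
{\rm (See \S\ref{proof.integrability} for the proof.)} If $\sigma$ is
commutative, then every compact minimal set is quasi-periodic.
\end{integrability}


\section{Integrable Hamiltonian systems}
\label{Hamiltonian}

Let $(X,\omega)$ be a connected symplectic manifold of dimension $2n$, on
which $\Gamma$ acts by symplectomorphisms. The main example is a complete
Hamiltonian flow. The action is {\it integrable} if it has invariant
$C^\infty$ functions $F_1,\ldots,F_q$ such that the form
$$\Omega=dF_1\wedge\cdots\wedge dF_q$$
is nonzero on a dense set and satisfies
$$\omega\wedge\Omega=0 .$$
This identity says that the regular levels of $(F_1,\ldots,F_q)$ are
isotropic. For $q=n$ it means that $\{F_i,F_j\}=0$, which is integrability
in the sense of Liouville. The case $q>n$ covers non-commutative
integrability.

We call the system of integrals {\it nowhere flat} if the Taylor series of
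$\Omega$ is nonzero at every point. Analytic integrals are automatically
nowhere flat. No other condition on the singularities will be imposed.

\paragraph{The structure of an integrable system.} We take
$\sigma=(\omega,F_1,\ldots,F_q)$.

\begin{lemma}\label{commutative}
If the system of integrals is nowhere flat, then $\sigma$ is commutative.
Moreover, each $\Delta(x)$ is isotropic, of dimension at most $2n-q$.
\end{lemma}

\begin{proof}
We compute with formal series at $x$. Let $\xi,\eta\in\kk(x)$. They
annihilate the $F_i$, so $i_\xi\Omega=i_\eta\Omega=0$. Contracting
$\omega\wedge\Omega=0$ with $\xi$ and $\eta$ gives
$\omega(\xi,\eta)\,\Omega=0$. The ring of formal series has no zero
divisors, and $\Omega\neq0$. Hence $\omega(\xi,\eta)=0$, and in particular
$\Delta(x)$ is isotropic. Since $\xi$ and $\eta$ preserve $\omega$,
$$i_{[\xi,\eta]}\omega={\cal L}_\xi\, i_\eta\omega
=d\,(i_\xi i_\eta\omega)+i_\xi\, d\,(i_\eta\omega)=0 ,$$
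and so $[\xi,\eta]=0$. Over the field of fractions, the common kernel of
the $dF_i$ has dimension $2n-q$. The exterior product of any $2n-q+1$
elements of $\kk(x)$ is therefore zero, which bounds $\dim\Delta(x)$.
\end{proof}

\begin{theorem}\label{main}
Consider an integrable symplectic flow or diffeomorphism.

{\rm (a)} If the manifold, the symplectic form, the action and the
integrals are real-analytic, then the orbit closure of every recurrent
point is quasi-periodic.

{\rm (b)} If the system of integrals is nowhere flat, in particular if it
is analytic, then the topological entropy on every compact invariant set is
zero, and every compact minimal set is quasi-periodic.

In both cases, the tori are isotropic, of dimension at most $2n-q$.
\end{theorem}

\begin{proof}
Combine Lemma \ref{commutative} with Theorems \ref{recurrence},
\ref{entropy} and \ref{integrability}. A quasi-periodic set $Y$ is minimal.
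By Lemma \ref{classes}, $T_yY\subset\Delta^k(y)$ for all $k$, so
$T_yY\subset\Delta(y)$ by Theorem \ref{finiteness}. This gives the last
assertion.
\end{proof}

By Poincar\'e recurrence, (a) also classifies the ergodic invariant
probability measures of an analytic integrable system. They are the Haar
measures of its quasi-periodic sets.

\paragraph{Polynomial integrals.} Let $M$ be a closed connected manifold of
dimension $n\geq2$, with a $C^\infty$ Riemannian metric. The classical
integrals of its geodesic flow are polynomial in the momenta, with
$C^\infty$ coefficients. These are exactly the fiberwise algebraic
functions of \cite{Ze} on $T^*M$. As in that paper, algebraicity along the
fibers makes up for the lack of analyticity along the base.

\begin{lemma}\label{polynomial}
If $F_1,\ldots,F_q$ are polynomial integrals of the geodesic flow and
$\Omega$ is not identically zero, then they form a nowhere flat system.
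\end{lemma}

\begin{proof}
Let $Z$ be the set of points where the Taylor series of $\Omega$ vanishes.
It is invariant under the flow. Suppose that $(x,p)\in Z$. In canonical
coordinates, each derivative in $x$ of a component of $\Omega$ restricts to
a polynomial on $T^*_xM$. This polynomial vanishes to infinite order at
$p$, so it is zero. Thus $Z$ is a union of fibers. Any two points of $M$
are joined by a geodesic, so $Z$ is either empty or all of $T^*M$.
\end{proof}

\begin{corollary}\label{geodesic}
Suppose that the geodesic flow of $M$ is integrable, in one of the
following ways:

{\rm (i)} the metric and the integrals are real-analytic, the integrals
being defined near the unit cotangent bundle;

{\rm (ii)} the metric is $C^\infty$ and the integrals are polynomial in the
momenta.

\noindent Then its topological entropy is zero, and its minimal sets are
tori with linear flows. The group $\pi_1(M)$ has subexponential growth. If
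$\pi_1(M)$ is finite, then the universal cover is rationally elliptic, that
is, $\bigoplus_i\pi_i\otimes{\bf Q}$ is finite dimensional. In this case
$$\chi(M)\geq0,\qquad b_i(M)\leq\binom{n}{i}\quad\mbox{for all } i .$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{main}(b) to $X=\{1-\epsilon<|p|<1+\epsilon\}$, using
Lemma \ref{polynomial} in case (ii). The rest follows from known results.
Exponential growth of $\pi_1(M)$ forces positive entropy \cite{Di}. A
closed simply connected manifold with a $C^\infty$ metric of zero entropy
is rationally elliptic, by Paternain's combination of theorems of Gromov,
Yomdin and F\'elix--Halperin \cite[Ch.~5]{Pa3}. A closed simply connected
rationally elliptic $n$-manifold has $\chi\geq0$ \cite[\S32]{FHT} and
$b_i\leq\binom ni$ \cite{Pav}. If $\pi_1(M)$ is finite, we apply this to
the universal cover, to which the integrals lift. The two inequalities then
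descend to $M$.
\end{proof}

For instance, a K3 surface carries no metric as in (i) or (ii). Neither
does a connected sum of three or more copies of ${\bf C}P^2$.

\subsection{Some comments}
\label{comments}

\paragraph{Example.} On $T^*{\bf T}^2$, take $H=p_1+\sqrt2\,p_2$, with the
second integral $F=p_1^2+p_2^2$. The Hamiltonian field of $F$ vanishes on
the zero section. There, the orbits of the $\R^2$-action generated by $H$
and $F$ are dense lines. However, $\Delta$ is the whole tangent plane of
the zero section. So the tori of Theorem \ref{main} need not be orbits of
the given commuting flows. The formal Killing fields supply the missing
directions.

\paragraph{Earlier results.} Kozlov \cite{Ko} showed that a closed
orientable surface of genus at least $2$ has no analytically integrable
geodesic flow. Kolokoltsov \cite{Kol} proved the same for smooth metrics
and polynomial integrals. In higher dimensions, Taimanov \cite{Ta} proved
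that analytic integrability makes $\pi_1(M)$ virtually abelian and gives
$b_1(M)\leq n$. In case (i), this is stronger than our statement about
$\pi_1(M)$, but it puts no restriction on simply connected manifolds.

Paternain \cite{Pa1,Pa2} obtained zero entropy and rational ellipticity
under hypotheses on the singularities, such as non-degeneracy, and
conjectured that integrability alone suffices. Bolsinov and Taimanov
\cite{BT1}, building on an example of Butler, found an analytic metric on a
$3$-manifold whose geodesic flow has positive entropy and is integrable by
$C^\infty$ functions. One of their integrals is flat along the set that
carries the entropy, so the hypothesis of Theorem \ref{main}(b) cannot be
dropped. The analytic case was left open, as was the inequality
$b_i(M)\leq\binom ni$; see \cite{BT2} for a discussion of these problems.

With two degrees of freedom, positive entropy yields a horseshoe
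\cite{Ka}, and a classical argument of Moser \cite{Mo} excludes a second
analytic integral. With more degrees of freedom there need not be a
horseshoe. To our knowledge, the conclusions of Theorem \ref{main} were not
known in that case without further hypotheses on the singularities.

\paragraph{Origin of the tools.} The classes $S^k(x)$ are Gromov's
infinitesimal orbits \cite{Gr}. The measurable part of Lemma
\ref{classes}(iii) is the argument behind Zimmer's algebraic hull
\cite{Zi}. The principle that integrability makes a group of jets virtually
abelian is that of Morales-Ruiz, Ramis and Sim\'o \cite{MRS}, who apply it
to the variational equations along a complex solution. Casale \cite{Ca}
formulated it for the Malgrange pseudogroup. Lemma \ref{commutative} is an
elementary form of this principle. What we add is its action on the secants
of an invariant set.

In \S\ref{proof.entropy} we follow Ruelle's proof of his entropy inequality
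\cite{Ru}. In \S\ref{proof.integrability} we gain invariance from close
returns, a device familiar from the work of Margulis and Ratner on
unipotent flows.

\paragraph{Other notions of integrability.} The symplectic form is not
essential. Following Bogoyavlenskij \cite{Bo}, let $\sigma$ consist of
commuting vector fields $Z_1,\ldots,Z_p$ and common first integrals
$F_1,\ldots,F_q$, with $p+q=m$. Assume that $Z_1\wedge\cdots\wedge Z_p$ and
$\Omega$ are nowhere flat. A formal Killing field annihilates the $F_j$, so
it can be written $\sum a_iZ_i$, with coefficients in the field of
fractions. It commutes with the $Z_j$, so $Z_ja_i=0$. Two such fields
commute. Hence $\sigma$ is commutative, and the three theorems of
\S\ref{Commutative} apply.

\begin{remark}{\em
Two questions are not settled here. For nowhere flat $C^\infty$ integrals,
we do not know whether a recurrent orbit whose closure is not minimal can
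exist. The estimates of \S\ref{proof.integrability} need the orbit to stay
in a compact part of $S$. Also, we obtain $b_i(M)\leq\binom ni$ only when
$\pi_1(M)$ is finite.}
\end{remark}


\section{Proofs}
\label{Proofs}

\subsection{Proof of Theorem \protect\ref{entropy}}
\label{proof.entropy}

Let $f$ be the element $1$ of $\Gamma$, and let $K$ be a compact invariant
set. By the variational principle, it suffices to show that $h_\mu(f)=0$
for each ergodic $f$-invariant probability measure $\mu$ on $K$. Apply
Lemma \ref{classes}(iii) to the group generated by $f$. It gives a point
$x$ all of whose classes $S^k(x)$ have full measure. Let $S$ and $P$ be as
in Corollary \ref{plane}.

Embed $X$ in a Euclidean space $\R^D$, and let $\lambda\geq1$ be a
Lipschitz constant for $f$ on $K$. Given $\epsilon>0$, choose a compact set
$E\subset S\cap K$ with $\mu(E)>1-\epsilon$. Put $E_N=E\cap f^{-N}E$, so
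that $\mu(E_N)>1-2\epsilon$. Over $E$, the invariant norm of $P$ is
comparable to the Euclidean norm. Hence there is $C\geq1$,
{\it independent of $N$}, such that
$$|D_yf^N(u)|\leq C|u|\qquad (y\in E_N,\ u\in P(y)).$$

Fix $N$. We claim that, for all sufficiently close $y,y'\in E_N$,
\begin{equation}\label{lipschitz}
|f^Ny-f^Ny'|\leq2C\,|y-y'| .
\end{equation}
Otherwise, since $E_N$ is compact, a sequence of pairs violating
(\ref{lipschitz}) would produce a unit secant $u$ of $S$ at a point of
$E_N$, with $|Df^N(u)|\geq2C$. This is impossible, because secants belong
to $P$.

Let ${\cal Q}_r$ be the partition of $K$ by the cubes of a grid of side
$r$. For $t\geq1$, a set of diameter at most $tr\sqrt D$ meets at most
$(ct)^D$ cubes, where $c=\sqrt D+2$. Let $Q\in{\cal Q}_r$, with $r$ small.
By (\ref{lipschitz}), $f^N(Q\cap E_N)$ meets at most $(2cC)^D$ cubes. In
any case, $f^N(Q\setminus E_N)$ meets at most $(c\lambda^N)^D$ cubes.
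Conditioning first on the partition $\{E_N,K\setminus E_N\}$, we get
$$h_\mu(f^N,{\cal Q}_r)\leq H_\mu(f^{-N}{\cal Q}_r\mid{\cal Q}_r)
\leq\log2+D\log(2cC)+2\epsilon D\log(c\lambda^N).$$
As $r\to0$, the left side tends to $h_\mu(f^N)=Nh_\mu(f)$
\cite[Theorem 8.3]{Wa}. Divide by $N$ and let $N\to\infty$. This gives
$h_\mu(f)\leq2\epsilon D\log\lambda$, and $\epsilon$ is arbitrary.
\hfill$\diamondsuit$

\subsection{Proof of Theorem \protect\ref{integrability}}
\label{proof.integrability}

Let $Y$ be a compact minimal set and $x\in Y$. Take $k$, $d$, $S$, $P$,
$\Phi$ and $\hat\OO\to\OO$ as in \S\ref{Commutative}. By Lemma
\ref{classes}(iii), $Y\subset S^j(x)$ for all $j$. So for $y\in Y$ and
$j\geq k$, the space $\Delta^{j-1}(y)$ has dimension $d$. Theorem
\ref{finiteness}, applied at $y$, then gives
\begin{equation}\label{equal}
P(y)=\Delta^k(y)=\Delta(y)\qquad(y\in Y).
\end{equation}
By Lemma \ref{isometric}, it is enough to show that $Y$ is a submanifold.

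\paragraph{Extending the frames.} Choose a smooth retraction $\rho$ from a
neighborhood of $\OO$ in $J^k$ onto $\OO$, preserving the fibers over $X$.
The map $\rho\circ j^k\sigma$ is defined on an open set $U\supset S$.
Pulling back $\hat\OO$ by this map gives a finite covering $\hat U\to U$,
with group $\Phi$. The frames define smooth, pointwise independent vector
fields $V_1,\ldots,V_d$ on $\hat U$. Fix a Riemannian metric on $\hat U$
for which they are orthonormal. For $v\in\R^d$, put $V_v=\sum v_iV_i$, and
let $\tau_v$ be the time-one map of $V_v$, where defined.

The group $\Gamma$ acts on the preimage of $S$ in $\hat U$, commuting with
$\Phi$. Choose a minimal subset $\hat Y$ of the preimage of $Y$. It is
compact and projects onto $Y$. Each $\gamma\in\Gamma$ lifts to a local
diffeomorphism near each point of $\hat Y$, and $D\gamma(V_i)=V_i$ along
$\hat Y$. We identify small open sets of $\hat U$ with their images in $X$.

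\begin{lemma}\label{flat}
For every $N$, the following quantities are $O(|v|^N)$ as $v\to0$,
uniformly for $y\in\hat Y$ and for $\gamma$ in a compact subset of
$\Gamma$:

{\rm (a)} the distance from $j^k\sigma(\tau_vy)$ to $\OO$;

{\rm (b)} the brackets $[V_i,V_j](\tau_vy)$;

{\rm (c)} the distance from $\gamma\tau_vy$ to $\tau_v\gamma y$.
\end{lemma}

\begin{proof}
In local coordinates, and with local equations for $\OO$, each quantity is
comparable to the norm of a smooth function of $(v,y,\gamma)$. By Taylor's
formula and compactness, it suffices to prove the estimates for fixed $y$
and $\gamma$. We write $\approx$ for equality up to a smooth function of
$v$ which is flat at $v=0$.

By (\ref{equal}) and Borel's lemma, there are smooth vector fields
$\eta_1,\ldots,\eta_d$ near $y$, with Taylor series in $\kk(y)$ and with
$\eta_i(y)=V_i(y)$. The tensors ${\cal L}_{\eta_i}\sigma$ are flat at $y$.
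By commutativity, so are the brackets $[\eta_i,\eta_j]$. Let $\psi_v$ be
the time-one map of $\eta_v=\sum v_i\eta_i$. For any tensor $T$,
$$\psi_v^*T-T=\int_0^1\psi_{tv}^*({\cal L}_{\eta_v}T)\,dt ,$$
and $\psi_{tv}y$ is at distance $O(|v|)$ from $y$. Taking $T=\sigma$ and
$T=\eta_i$, we obtain
\begin{equation}\label{formal}
j^k\sigma(\psi_vy)\approx(\psi_v)_*\,j^k_y\sigma,\qquad
\eta_i(\psi_vy)\approx D_y\psi_v(V_i(y)).
\end{equation}
The jet $(\psi_v)_*j^k_y\sigma$ belongs to $\OO$. Together with the frame
$(D_y\psi_v(V_i(y)))_i$, it forms a point of $\hat\OO$, which for small $v$
lies on the sheet corresponding to $y$. The definition of the $V_i$ and
(\ref{formal}) therefore give
$$V_i(\psi_vy)\approx D_y\psi_v(V_i(y))\approx\eta_i(\psi_vy).$$
Thus $t\mapsto\psi_{tv}y$ is an integral curve of $V_v$ up to a flat error.
By Gronwall's lemma,
\begin{equation}\label{same}
\tau_vy\approx\psi_vy .
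\end{equation}

Now (a) follows from (\ref{formal}) and (\ref{same}). For (c), note that
the fields $\gamma_*\eta_i$ have the required properties at $\gamma y$, and
apply (\ref{same}) at both points. For (b), we use the variation formula
and the flatness of the $[\eta_i,\eta_j]$:
$$\frac{\partial}{\partial v_i}\,\psi_vy
=\int_0^1D\psi_{(1-t)v}\bigl(\eta_i(\psi_{tv}y)\bigr)\,dt
\approx\eta_i(\psi_vy).$$
Hence $\partial_{v_i}\tau_vy\approx V_i(\tau_vy)$. Differentiate with
respect to $v_j$, and antisymmetrize in $i$ and $j$. This gives
$[V_i,V_j](\tau_vy)\approx0$.
\end{proof}

\paragraph{The directions which preserve $\hat Y$.} Let $L$ be the set of
$l\in\R^d$ such that every integral curve of $V_l$ starting in $\hat Y$
stays in $\hat Y$. These curves are complete. The set $L$ is stable under
scalar multiplication. It is stable under addition by the Lie--Trotter
formula, since $\hat Y$ is compact. So $L$ is a linear subspace.

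By Lemma \ref{flat}(b), the brackets $[V_i,V_j]$ vanish on $\hat Y$. Hence,
for $l\in L$, the derivative of $\tau_l$ preserves each $V_i$ along
$\hat Y$. The same holds for the elements of $\Gamma$. Consequently the
maps $\tau_l\gamma$ define an action of the abelian group $\Gamma\times L$
on $\hat Y$.

For $a$ in a compact subset of $\Gamma\times L$ and $y\in\hat Y$, we have
uniformly
\begin{equation}\label{commute}
\dist(a\tau_vy,\ \tau_vay)=O(|v|^N).
\end{equation}
For $a\in\Gamma$, this is Lemma \ref{flat}(c). For $a=\tau_l$, consider the
curve $c(s)=\tau_v\tau_{sl}y$, $0\leq s\leq1$. The points $y_s=\tau_{sl}y$
are in $\hat Y$. By Lemma \ref{flat}(b),
$$(\tau_v^*V_l-V_l)(y_s)=\int_0^1(\tau_{tv}^*[V_v,V_l])(y_s)\,dt=O(|v|^N).$$
So $c'(s)=V_l(c(s))+O(|v|^N)$, and Gronwall's lemma gives (\ref{commute}).
The general case follows by composition.

From now on, $N=m+3$.

\begin{lemma}\label{displacement}
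To each pair of sufficiently close points $y,y'\in\hat Y$, one can assign a
vector $\delta=\delta(y,y')\in\R^d$, with $|\delta|$ uniformly comparable
to $\dist(y,y')$, such that
$$\dist(y',\tau_\delta y)=O(|\delta|^N).$$
For $a$ in a compact subset of $\Gamma\times L$, we have uniformly
\begin{equation}\label{drift}
\delta(ay,ay')=\delta(y,y')+O(|\delta(y,y')|^N).
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\hat Y$, and let $g$ be a submersion defining $\OO$ near
$j^k\sigma(z)$. By Lemma \ref{classes}(ii) and (\ref{equal}), the kernel of
$D_z(g\circ j^k\sigma)$ is $P(z)$. Choose $m-d$ components of
$g\circ j^k\sigma$ with independent differentials at $z$, and denote them
collectively by $h$. Complete them to a coordinate system $(s,h)$ near $z$.
Then $h=0$ on $\hat Y$, and $h(\tau_vy)=O(|v|^N)$ for $y\in\hat Y$ near
$z$, by Lemma \ref{flat}(a).

Since $D_zs$ is an isomorphism on $P(z)$, the map $v\mapsto s(\tau_vy)$ is
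a diffeomorphism near $0$, uniformly for $y$ near $z$. Define $\delta$ by
$s(\tau_\delta y)=s(y')$. It has the stated properties. To define it for
all close pairs, cover $\hat Y$ by finitely many such charts, and choose
one of them for each pair.

Let $\delta'=\delta(ay,ay')$, so that $|\delta'|=O(|\delta|)$. By
(\ref{commute}), the point $ay'$ is within $O(|\delta|^N)$ of
$\tau_\delta ay$. It is also within $O(|\delta|^N)$ of $\tau_{\delta'}ay$.
The maps $v\mapsto\tau_vay$ are uniformly bi-Lipschitz near $0$, and
(\ref{drift}) follows.
\end{proof}

\paragraph{Close returns.} Let $A$ be the quotient of $\Gamma\times L$ by
the kernel of its action on $\hat Y$. An element fixing a point fixes its
$\Gamma$-orbit, which is dense. Hence $A$ acts freely.

\begin{lemma}\label{compact}
The group $A$ is compact.
\end{lemma}

\begin{proof}
Suppose not. Being a compactly generated abelian Lie group, $A$ then
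contains an infinite discrete cyclic subgroup. Let $a\in\Gamma\times L$
represent a generator. There is a closed ball $B\subset L$ around $0$ such
that $\tau_la^t$ is nontrivial in $A$ for all $l\in B$ and all integers
$t\geq1$. We take $B$ so small that the maps $l\mapsto\tau_lz$, for
$z\in\hat Y$, are uniformly bi-Lipschitz on it.

Let $Q$ be a large integer. Among $Q+1$ consecutive points of an $a$-orbit
in $\hat Y$, two are at distance $O(Q^{-1/m})$. So there are $y\in\hat Y$
and $1\leq t\leq Q$ with $\dist(y,a^ty)=O(Q^{-1/m})$. Choose $l\in B$
minimizing $\dist(y,\tau_la^ty)$, and put
$$b=\tau_la^t,\qquad v=\delta(y,by),\qquad r=|v| .$$
Since $A$ acts freely, $r>0$. Also $r=O(Q^{-1/m})$, and therefore
\begin{equation}\label{time}
t=O(r^{-m}).
\end{equation}

As $Q\to\infty$, we have $l\to0$, so the minimum is interior to $B$. The
geodesic segment from $y$ to $by$ is thus orthogonal at $by$ to all the
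$V_w$ with $w\in L$. Its unit tangent vector is $V_{v/r}+o(1)$. Along a
subsequence, $v/r$ therefore converges to a unit vector $u\perp L$.

Consider the points $y_j=b^jy\in\hat Y$. Fix $R>0$ and let $|j|\leq R/r$.
The pair $(y_j,y_{j+1})$ is obtained from $(y,by)$ by applying $|j|(t+1)$
maps among $a^{\pm1}$ and $\tau_{\pm l}$. By (\ref{time}), the number of
these maps is $O(r^{-m-1})$. As long as the vector $\delta$ of the pair has
norm at most $2r$, each map changes it by $O(r^{m+3})$, according to
(\ref{drift}). The total change is then $O(r^2)$. So, for large $Q$, the
bound $2r$ persists by induction, and
$$\delta(y_j,y_{j+1})=v+O(r^2),\qquad
\dist(y_{j+1},\tau_vy_j)=O(r^2)\qquad(|j|\leq R/r).$$

Let $c_Q$ be the broken geodesic with $c_Q(jr)=y_j$. On $[-R,R]$, its
velocity is $V_u+o(1)$, and it stays within $O(r)$ of $\hat Y$. By Ascoli's
theorem and a diagonal argument in $R$, a subsequence converges to an
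integral curve of $V_u$, defined on $\R$ and contained in $\hat Y$.

The set of points of $\hat Y$ whose whole $V_u$-orbit lies in $\hat Y$ is
therefore nonempty. It is closed. It is $\Gamma$-invariant, because
$\Gamma$ preserves $V_u$ along $\hat Y$. By minimality it equals $\hat Y$,
which means that $u\in L$. This contradicts $u\perp L$ and $|u|=1$.
\end{proof}

\paragraph{End of the proof.} An $A$-orbit is now compact and
$\Gamma$-invariant, so it is all of $\hat Y$. The image of $L$ in $A$ is
open. This is clear if $\Gamma=\Z$. If $\Gamma=\R$, the generator of the
flow is a Killing field of $\sigma$, so by (\ref{equal}) it belongs to $P$
along $Y$. Its coefficients in the frame $(V_i)$ are continuous and
invariant on $\hat Y$, hence constant. It thus coincides on $\hat Y$ with
some $V_l$, where $l\in L$, and $L\to A$ is onto.

In both cases, $\hat Y$ is a finite union of compact $L$-orbits. The $V_i$
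are pointwise independent, so these orbits are embedded tori. The preimage
of $Y$ in $\hat U$ is the union of the images of $\hat Y$ under $\Phi$.
These are minimal sets, so any two of them are equal or disjoint. Hence the
preimage is a submanifold, and so is $Y$. Lemma \ref{isometric} completes
the proof. \hfill$\diamondsuit$


\begin{thebibliography}{MRS}

\bibitem[BM]{BM} E. Bierstone, P. Milman, Semianalytic and subanalytic
sets, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem[Bo]{Bo} O. Bogoyavlenskij, Extended integrability and
bi-Hamiltonian systems, Comm. Math. Phys. 196 (1998), 19--51.

\bibitem[BT1]{BT1} A. Bolsinov, I. Taimanov, Integrable geodesic flows with
positive topological entropy, Invent. Math. 140 (2000), 639--650.

\bibitem[BT2]{BT2} A. Bolsinov, I. Taimanov, Integrable geodesic flows on
the suspensions of toric automorphisms, Proc. Steklov Inst. Math. 231
(2000), 42--58.

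\bibitem[Ca]{Ca} G. Casale, Morales--Ramis theorems via Malgrange
pseudogroup, Ann. Inst. Fourier 59 (2009), 2593--2610.

\bibitem[Di]{Di} E. Dinaburg, On the relations among various entropy
characteristics of dynamical systems, Math. USSR Izv. 5 (1971), 337--378.

\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin, J.-C. Thomas, {\it Rational
homotopy theory}, Springer, 2001.

\bibitem[Gr]{Gr} M. Gromov, Rigid transformations groups, in
{\it G\'eom\'etrie diff\'erentielle (Paris, 1986)}, Hermann, 1988, 65--139.

\bibitem[Ka]{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits
for diffeomorphisms, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem[KN]{KN} S. Kobayashi, K. Nomizu, {\it Foundations of differential
geometry}, vol.~I, Interscience, 1963.

\bibitem[Kol]{Kol} V. Kolokoltsov, Geodesic flows on two-dimensional
manifolds with an additional first integral that is polynomial in the
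velocities, Math. USSR Izv. 21 (1983), 291--306.

\bibitem[Ko]{Ko} V. Kozlov, Topological obstructions to the integrability
of natural mechanical systems, Soviet Math. Dokl. 20 (1979), 1413--1415.

\bibitem[MRS]{MRS} J. Morales-Ruiz, J.-P. Ramis, C. Sim\'o, Integrability
of Hamiltonian systems and differential Galois groups of higher variational
equations, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 845--884.

\bibitem[Mo]{Mo} J. Moser, {\it Stable and random motions in dynamical
systems}, Princeton University Press, 1973.

\bibitem[Pa1]{Pa1} G. Paternain, On the topology of manifolds with
completely integrable geodesic flows, Ergodic Theory Dynam. Systems 12
(1992), 109--121.

\bibitem[Pa2]{Pa2} G. Paternain, On the topology of manifolds with
completely integrable geodesic flows II, J. Geom. Phys. 13 (1994),
289--298.

\bibitem[Pa3]{Pa3} G. Paternain, {\it Geodesic flows}, Birkh\"auser, 1999.

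\bibitem[Pav]{Pav} A. Pavlov, Estimates for the Betti numbers of rationally
elliptic spaces, Siberian Math. J. 43 (2002), 1080--1085.

\bibitem[Ru]{Ru} D. Ruelle, An inequality for the entropy of differentiable
maps, Bol. Soc. Brasil. Mat. 9 (1978), 83--87.

\bibitem[Ta]{Ta} I. Taimanov, Topological obstructions to integrability of
geodesic flows on non-simply-connected manifolds, Math. USSR Izv. 30
(1988), 403--409.

\bibitem[Wa]{Wa} P. Walters, {\it An introduction to ergodic theory},
Springer, 1982.

\bibitem[Ze]{Ze} A. Zeghib, On Gromov's theory of rigid transformation
groups: a dual approach, Ergodic Theory Dynam. Systems 20 (2000), 935--946.

\bibitem[Zi]{Zi} R. Zimmer, {\it Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
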